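\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\D}{\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Strong convergence for two coupled random matrices at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the joint behavior, as $n\to\infty$, of two $n\times n$ Hermitian matrices coupled by the weight
\[
\exp\left(n\tau\Tr M_1M_2\right).
\]
The matrices either have prescribed spectra or come from the 2 matrix model with polynomial potentials. We show that all mixed moments converge for every $\tau$, and we determine exactly when the operator norms of all polynomials in the two matrices converge to those of the limit. This happens if and only if neither matrix has outlying eigenvalues and the two have equally many eigenvalues below each spectral gap that stays open between them. No convexity, smallness or regularity is assumed. The proof joins the two matrices by a Brownian bridge and shows that a conditioned resolvent remains bounded along it.
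\end{abstract}

\section{Introduction}
\subsection{2 matrix models and their angular variables}
The 2 matrix model is the probability measure
\begin{equation}\label{eq:2MM}
Z_n^{-1}\exp\left(-n\Tr\left(V(M_1)+W(M_2)-\tau M_1M_2\right)\right)\D M_1\D M_2
\end{equation}
on pairs of $n\times n$ Hermitian matrices. We take $\tau>0$, which can be arranged by changing the sign of $M_2$, and we write $\tr=n^{-1}\Tr$.

Fix the two spectra and collect them in diagonal matrices $A_n$ and $B_n$. Up to a simultaneous conjugation, the pair is then distributed as $(A,B)=(A_n,UB_nU^*)$, where the unitary matrix $U$ has the law
\begin{equation}\label{eq:HCIZ}
\frac{e^{n\tau\Tr(A_nUB_nU^*)}}{I_n(\tau A_n,B_n)}\D U,\qquad
I_n(A,B)=\int e^{n\Tr(AUBU^*)}\D U.
\end{equation}
Here $\D U$ is the Haar measure and $I_n$ is the Harish-Chandra--Itzykson--Zuber integral. We call $(A,B)$ the \emph{HCIZ ensemble}.

The theory of biorthogonal polynomials begins by integrating out $U$, which leaves a determinantal process of eigenvalues \cite{EM}. For $W(y)=y^4/4$ and even $V$, sine and Airy universality for $M_1$ was proved by Duits and Kuijlaars \cite{DK} in the one-cut case and by Mo \cite{Mo} for any number of cuts. Even quartic $W$ were treated in \cite{DKM}.

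These results describe one matrix at a time. They do not give the spectrum of $M_1+M_2$ or of $i[M_1,M_2]$. Nor do they give the mixed traces, which encode boundary conditions for the Ising model on random surfaces. Such quantities depend on $U$, and the relevant notions of limit are the following.

\begin{definition}
Let $a,b$ be self-adjoint elements of a $C^*$-algebra with a faithful tracial state $\varphi$. A pair $(A,B)$ of random matrices \emph{converges in distribution} to $(a,b)$ if $\tr F(A,B)\to\varphi(F(a,b))$ in probability for every noncommutative polynomial $F$. It \emph{converges strongly} if, in addition, $\|F(A,B)\|\to\|F(a,b)\|$ in probability for every $F$.
\end{definition}

We write $S_\mu$ for the support of a measure $\mu$. A Hermitian matrix whose spectral measure tends to $\mu$ has \emph{no outliers} if the largest distance from its eigenvalues to $S_\mu$ tends to zero in probability. Strong convergence means that no self-adjoint polynomial in $A$ and $B$ has outliers.

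\subsection{Rigorous results in the convex and weakly coupled cases}
Strong convergence was proved by Haagerup and Thorbj\o rnsen \cite{HT} for independent GUE matrices, and by Male \cite{Ma} for GUE matrices together with an independent strongly convergent family. Collins and Male \cite{CM} proved it for (\ref{eq:HCIZ}) at $\tau=0$, provided $A_n$ and $B_n$ have no outliers.

For interacting matrices, the results that we know of require a convex action \cite{GS}, \cite{JNP} or a perturbative regime. The action in (\ref{eq:2MM}) is never convex for large $\tau$. For the HCIZ ensemble, even convergence in distribution appears to be known only for small $\tau$ \cite{CGM}.

At arbitrary coupling, Matytsin's approach \cite{Mat} has led to the following results, which we will use.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item (Guionnet and Zeitouni \cite{GZ}) Suppose that $\tr A_n^2$ and $\|B_n\|$ are bounded and that the spectral measures of $A_n$ and $B_n$ converge weakly. Then $n^{-2}\log I_n(A_n,B_n)$ has a limit, which depends only on the two limiting measures.
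\item (Guionnet \cite{G}) Let $V$ and $W$ be real polynomials of even degree at least $4$ with positive leading coefficients. Then the spectral measures of $M_1$ and $M_2$ in (\ref{eq:2MM}) converge in probability to deterministic measures.
\end{enumerate}
\end{theorem}

The closest results on mixed moments are those of Belinschi, Guionnet and Huang \cite{BGH}, who treat the moments of the HCIZ ensemble that are linear in $B$, and of Eynard and Orantin \cite{EO}, who solve the planar loop equations for the mixed traces of (\ref{eq:2MM}). In this paper we prove convergence in distribution, and characterize strong convergence, for every $\tau$.

\section{Statement of results}
Let $A_n$ and $B_n$ be real diagonal matrices of bounded norm whose spectral measures converge weakly to $\mu$ and $\nu$. These measures are arbitrary. In particular, they may have atoms or infinitely many gaps.

\begin{theorem}\label{thm:main1}
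For every $\tau>0$ the HCIZ ensemble converges in distribution to a pair $(a,b)$ that depends only on $\mu$, $\nu$ and $\tau$.
\end{theorem}

Let $\sigma$ be a standard semicircular element free from $(a,b)$, and let $\rho_s$ be the distribution of
\begin{equation}\label{eq:xs}
(1-s)a+sb+\sqrt{s(1-s)/\tau}\,\sigma,\qquad 0\le s\le1.
\end{equation}
Thus $\rho_0=\mu$ and $\rho_1=\nu$. The family $\rho_s$ is the limit shape of nonintersecting Brownian bridges from $\mu$ to $\nu$.

\begin{definition}
A level $\alpha\in(0,1)$ is \emph{open} if, for every $s\in[0,1]$, the support of $\rho_s$ has a gap with mass $\alpha$ to its left. For an open level, $N_\alpha(A_n)$ denotes the number of eigenvalues of $A_n$ to the left of the midpoint of the corresponding gap of $\mu$. The number $N_\alpha(B_n)$ is defined in the same way with $\nu$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main2}
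For every $\tau>0$ the following are equivalent.
\begin{enumerate}
\item The HCIZ ensemble $(A,B)$ converges strongly to $(a,b)$.
\item For each $s\in[0,1]$, the matrix $(1-s)A+sB$ has no outliers.
\item The matrices $A_n$ and $B_n$ have no outliers, and for each open level $\alpha$ we have $N_\alpha(A_n)=N_\alpha(B_n)$ for all large $n$.
\end{enumerate}
If they hold, then for every polynomial $F$ and $\eps>0$ there is $c>0$ such that, for large $n$,
\begin{equation}\label{eq:exp}
\Prob\Big(\big|\,\|F(A,B)\|-\|F(a,b)\|\,\big|>\eps\Big)\le e^{-cn}.
\end{equation}
\end{theorem}

\begin{remark}\label{re:open}
There are no open levels if $S_\mu$ or $S_\nu$ is an interval, or more generally if $\mu$ and $\nu$ have no gaps at a common level. The theorem of Collins and Male then holds unchanged at every coupling. On the other hand, a common level with gaps of lengths $g_0$ and $g_1$ is open as soon as $\tau g_0g_1>2$ (see Section \ref{se:outliers}). In that case, moving a single eigenvalue of $A_n$ from one part of $S_\mu$ to another can destroy strong convergence.
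\end{remark}

For the 2 matrix model we obtain the following.

\begin{theorem}\label{thm:main3}
Let $V$ and $W$ be real polynomials of even degree at least $4$ with positive leading coefficients, and let $\tau>0$. Then $(M_1,M_2)$ converges in distribution. It converges strongly if and only if $M_1$ and $M_2$ have no outliers and $\Prob(N_\alpha(M_1)=N_\alpha(M_2))\to1$ for each open level $\alpha$.
\end{theorem}

The conditions in Theorem \ref{thm:main3} involve only the determinantal process of eigenvalues. We do not determine here which potentials satisfy them.

The main difficulty is that no concentration inequality or $1/n$ expansion for general observables is available for (\ref{eq:HCIZ}) at large $\tau$. We join $A$ to $B$ by a matrix Brownian bridge $X_s$ and reveal it gradually. Condition 3 ensures that $X_s$ has no outliers (Section \ref{se:outliers}). Convexity of $\log I_n$ and the FKG inequality show that polynomials in the future of the bridge concentrate on every vector known at time $s$ (Section \ref{se:vectors}). The failure probability is exponentially small, so this holds at once on any known subspace of dimension $o(n)$. An outlier created just after time $s$ would have to be visible on such a subspace, and Section \ref{se:invert} turns this into a contradiction.

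\section{Brownian bridges and loop equations}
After multiplying $A$ and $B$ by $\sqrt\tau$, we may assume that $\tau=1$.

\subsection{Negligible random variables}
All random quantities depend on $n$. An event is \emph{rare} if its probability is at most $e^{-cn}$ for some $c>0$ and all large $n$. Write $\|Z\|_k$ for the $L^k$ norm of a random variable $Z$. We call $Z$ \emph{bounded} if $\limsup_n\|Z\|_{\delta n}<\infty$ for some $\delta>0$. We call it \emph{negligible}, and write $Z\approx0$, if
\[
\lim_{\delta\downarrow0}\limsup_{n\to\infty}\|Z\|_{\delta n}=0.
\]
By the inequalities of Markov and H\"older, a bounded $Z$ is negligible if and only if $\{|Z|>\eps\}$ is rare for every $\eps>0$. The product of a bounded and a negligible variable is negligible. A matrix is called bounded if its operator norm is. GUE matrices, normalized by $\E\tr G^2=1$, are bounded.

Given a countable list of rare events, a \emph{typical sequence} is a choice of one sample point for each $n$ in an infinite set, such that every event of the list is eventually avoided. Any event $\mathcal E$ that is not rare contains a typical sequence. Indeed, for each $m$ there are arbitrarily large $n$ for which $\mathcal E$ is more likely than the union of the first $m$ events of the list. Hence a bounded variable that tends to zero along every typical sequence is negligible. In each application, the list consists of the countably many rare events used in the argument.

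\begin{lemma}\label{le:ibp}
Let $\xi$ be a complex vector field on the sample space, with divergence defined by $\E[f\operatorname{div}\xi]=-\E[\xi f]$. Suppose that $n^{-1}\operatorname{div}\xi=Z+R$, and put $\Gamma=|\xi Z|+|\xi\bar Z|$. Then for every integer $k\ge1$,
\[
\|Z\|_{2k}\le\|R\|_{2k}+\left(k\|\Gamma\|_k/n\right)^{1/2}.
\]
In particular, $Z\approx0$ if $R=0$ and $\Gamma$ is bounded.
\end{lemma}
\begin{proof}
Taking $f=Z^{k-1}\bar Z^k$ gives $\E|Z|^{2k}\le\E|R||Z|^{2k-1}+\frac kn\E\,\Gamma|Z|^{2k-2}$. Now apply H\"older's inequality.
\end{proof}

\subsection{The matrix bridge}
Conjugate $(A,B)$ by an independent Haar unitary. Let $\Xi_s$ be an independent Hermitian Brownian bridge with $\E\tr\Xi_s^2=s(1-s)$, and put
\[
X_s=(1-s)A+sB+\Xi_s,\qquad 0\le s\le1.
\]
Let $\F_s$ be the $\sigma$-algebra generated by the path up to time $s$, and let $\lambda_1(s)\le\dots\le\lambda_n(s)$ be the eigenvalues of $X_s$. By Gaussian concentration there are constants $r$ and $C$ such that, for each $h>0$, outside a rare event we have
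\begin{equation}\label{eq:holder}
\sup_s\|X_s\|\le r,\qquad\sup_{|s-t|\le h}\|X_s-X_t\|\le C\sqrt h.
\end{equation}

On the two conjugation orbits, $e^{n\Tr AB}$ is a constant multiple of the heat kernel $e^{-n\Tr(A-B)^2/2}$. So $X$ is a Hermitian Brownian motion conditioned to run from one orbit to the other. It is a Markov process, and its eigenvalues are nonintersecting Brownian bridges of variance $1/n$ per unit time. Time reversal exchanges the roles of $A$ and $B$.

Given $\F_s$ with $s<1$, the matrix $B$ has density proportional to
\begin{equation}\label{eq:cond}
\exp\left(n\Tr(X_sB)/(1-s)\right)
\end{equation}
on its orbit. For $t\ge s$ we can write
\begin{equation}\label{eq:future}
X_t=\frac{1-t}{1-s}X_s+\frac{t-s}{1-s}B+\sqrt{\frac{(t-s)(1-t)}{1-s}}\,G,
\end{equation}
where $G$ is a GUE matrix independent of $\F_s$ and $B$. For $0<s<1$ the eigenvalues of $X_s$ have density proportional to
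\begin{equation}\label{eq:density}
\Delta(\lambda)^2\exp\left(-\frac{n\sum\lambda_i^2}{2s(1-s)}\right)
I_n\left(\frac{\lambda}{s},A_n\right)I_n\left(\frac{\lambda}{1-s},B_n\right),
\end{equation}
where $\Delta(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i)$. We need a classical consequence of total positivity (compare \cite{KR}).

\begin{lemma}\label{le:tp}
For $c>0$, the function $D(\lambda)=\Delta(\lambda)I_n(c\lambda,B)$ on $\lambda_1<\dots<\lambda_n$ satisfies $\partial_i\partial_j\log D\ge0$ for $i\ne j$, and it is log-concave.
\end{lemma}
\begin{proof}
By continuity we may assume that $B$ has distinct eigenvalues $b_j$. Then $D$ is a constant multiple of $\det(e^{nc\lambda_ib_j})$. Write it as $d(x,y)$ with $x=\lambda_i$ and $y=\lambda_j$. The Pl\"ucker relation reads
\[
d(x,y)d(x',y')-d(x,y')d(x',y)=d(x,x')d(y,y').
\]
Take $x'$ and $y'$ slightly larger than $x$ and $y$. Since $d$ has the sign of $\Delta$, the two factors on the right have the same sign. This proves the first claim.

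Adding $t$ to all $\lambda_i$ adds a constant multiple of $t$ to $\log D$. So the Hessian of $\log D$ has zero row sums and nonnegative off-diagonal entries. Such a matrix is negative semidefinite.
\end{proof}

\begin{proposition}\label{pro:marg}
For $0<s<1$, the Wasserstein distance $W_1$ between the spectral measure of $X_s$ and a certain deterministic measure is negligible. This measure depends only on $\mu$, $\nu$ and $s$.
\end{proposition}
\begin{proof}
The functions $n^{-2}\log I_n$ in (\ref{eq:density}) are Lipschitz in the empirical measure for $W_1$, uniformly in $n$. They converge by Theorem \ref{thm:known}. The large deviation principle for the GUE \cite{BG} holds for $W_1$, by exponential tightness. Varadhan's lemma therefore gives a large deviation principle for (\ref{eq:density}) at speed $n^2$, with a good rate function.

Let $\rho$ be a zero of this rate function. Every neighborhood of $\rho$ has probability $e^{-o(n^2)}$. By Lemma \ref{le:tp}, the density (\ref{eq:density}) is a Gaussian density times a log-concave function. The distance from the empirical measure to $\rho$ is an $n^{-1/2}$-Lipschitz function of $\lambda$, so it concentrates around its median at speed $n^2$. The median must therefore tend to zero.
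\end{proof}

\subsection{Loop equations and convergence in distribution}
\begin{lemma}\label{le:loop}
Let $0\le s<1$ and let $T$ be an $\F_s$-measurable matrix of trace norm at most $1$. Let $F_1,F_2$ be words in $X_s$, $B$ and GUE matrices $G,G',\dots$ that are independent of each other and of $(\F_s,B)$. Then each of
\[
\Tr(TF_1GF_2),\qquad(1-s)^{-1}\Tr(TF_1[X_s,B]F_2)
\]
differs by a negligible amount from a finite sum of terms $\pm\tr(F')\Tr(TF'')$. The words $F',F''$ depend only on $F_1,F_2$, and $\deg F'+\deg F''\le\deg F_1+\deg F_2$. Moreover, for every $k$,
\begin{equation}\label{eq:comm}
\Tr(T[X_s,B^k])\approx0.
\end{equation}
\end{lemma}
\begin{proof}
Put $K=F_2TF_1$. The vector field $\dot G=K$ has divergence
\[
\sum_{K=K_1GK_2}\Tr K_1\Tr K_2-n\Tr(KG).
\]
The vector field $\dot B=[K,B]$ is the combination, with coefficients $K_{ij}$, of the fields $\dot B=[E_{ij},B]$. These preserve the invariant measure on the orbit. By (\ref{eq:cond}), its divergence is
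\[
\sum_{K=K_1BK_2}\big(\Tr K_1\Tr(BK_2)-\Tr(K_1B)\Tr K_2\big)-\frac n{1-s}\Tr(K[X_s,B]).
\]
In each product, exactly one trace contains $T$. After division by $n$, these expressions and their derivatives along the fields are bounded, so Lemma \ref{le:ibp} applies.

For (\ref{eq:comm}), take $K=\sum_{i+j=k-1}B^iTB^j$. The sum over factorizations telescopes to $\sum_{i+j=k-1}\big(\Tr(B^iT)\Tr B^j-\Tr B^i\Tr(B^jT)\big)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
We show by induction on $d$ that the normalized trace of each word of degree $d$ in $A$, $B$ and independent GUE matrices is a constant plus a negligible term. Use Lemma \ref{le:loop} at time $0$ with $T=1/n$. A word that contains a GUE matrix reduces to words of lower degree. Any other word can be reordered to $A^iB^{d-i}$, modulo products of traces of lower degree. Therefore
\[
\tr X_s^d\approx\sum_{i=0}^d\binom di(1-s)^is^{d-i}\tr(A^iB^{d-i})+\text{constant}.
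\]
By Proposition \ref{pro:marg}, the left side is a constant plus a negligible term. Taking $d+1$ values of $s$, we can solve for each $\tr(A^iB^{d-i})$. All constants depend only on $\mu$ and $\nu$. The GNS construction now gives $(a,b)$.
\end{proof}

The proof also gives the joint limit $(x_s)_{0\le s\le1}$ of the bridge, which generates a $C^*$-algebra $\mathcal A$ with a faithful trace $\varphi$. By (\ref{eq:holder}), $\|x_s-x_t\|\le C|s-t|^{1/2}$. By asymptotic freeness of the GUE, $x_s$ has the distribution $\rho_s$ of (\ref{eq:xs}).

From now on we fix a rational $\kappa\in(0,\frac12)$. The density of a free convolution with a semicircle law is H\"older continuous of exponent $\frac13$, with a bound depending only on the variance \cite{Bi1}. By Privalov's theorem its Hilbert transform is also H\"older continuous. Thus $\ell_s(x)=\int\log|x-y|\D\rho_s(y)$ is Lipschitz and satisfies
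\begin{equation}\label{eq:biane}
|\ell_s(x+\theta)+\ell_s(x-\theta)-2\ell_s(x)|\le C\theta^{4/3},\qquad \theta>0,
\end{equation}
both uniformly for $s\in[\kappa,1-\kappa]$.

\section{The absence of outliers along the bridge}\label{se:outliers}
We use two standard properties of nonintersecting Brownian bridges \cite{CH}. First, given everything else, consecutive paths on a time interval are Brownian bridges conditioned to avoid each other and the two neighboring paths. Second, this conditional law is stochastically increasing in the endpoints and in the neighboring paths.

\begin{proposition}\label{pro:noout}
Assume condition 3 of Theorem \ref{thm:main2}. Then for every $s\in[0,1]$ we have $\max_i\operatorname{dist}(\lambda_i(s),S_{\rho_s})\approx0$.
\end{proposition}
\begin{proof}
Fix rational numbers $0<s_1<s_2<1$ and $\delta>0$, and let $k=\lfloor\delta n\rfloor$. Let $\bar\lambda_i$ be the linear function that agrees with $\lambda_i$ at $s_1$ and $s_2$, and put $\lambda_j=+\infty$ for $j>n$. We claim that outside a rare event, for all $i$,
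\begin{equation}\label{eq:concave}
\lambda_{i+k}\ge\bar\lambda_i\text{ on }[s_1,s_2]\quad\Longrightarrow\quad
\lambda_i\ge\bar\lambda_i-2C\sqrt\delta\text{ on }[s_1,s_2].
\end{equation}
To see this, resample the paths $i,\dots,i+k-1$. Remove the path below them and lower all their endpoints to the line $\bar\lambda_i-C\sqrt\delta$. This can only lower the paths. Without the path above them, they would be this line plus the eigenvalues of a Hermitian Brownian bridge of size at most $k$. That bridge has norm less than $C\sqrt\delta$ outside a rare event. Under the hypothesis in (\ref{eq:concave}), avoiding the path above is therefore a conditioning on an event of probability tending to $1$. The claim follows.

Now take a typical sequence and indices $i=i_n$. After passing to a subsequence, $i/n\to\alpha$ and, by (\ref{eq:holder}), $\lambda_i$ converges uniformly to a path $\gamma$. We must show that $\gamma(s)\in S_{\rho_s}$.

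Let $\gamma_-(s)\le\gamma_+(s)$ be the lower and upper $\alpha$-quantiles of $\rho_s$, with $\gamma_-=-\infty$ if $\alpha=0$ and $\gamma_+=+\infty$ if $\alpha=1$. Then $\gamma_-\le\gamma\le\gamma_+$. The finite quantiles are continuous in $s$, and they are the only points of $S_{\rho_s}$ in $[\gamma_-(s),\gamma_+(s)]$.

Since $\liminf\lambda_{i+k}\ge\gamma_+$, (\ref{eq:concave}) shows that $\gamma$ is locally concave where $\gamma<\gamma_+$. By symmetry it is locally convex where $\gamma>\gamma_-$. The finite quantiles are themselves limit paths, obtained by letting $i/n$ tend to $\alpha$ slowly. Hence $\gamma_-$ is locally concave and $\gamma_+$ is locally convex wherever $\gamma_-<\gamma_+$. The nonnegative functions
\[
f_-=\gamma-\gamma_-,\qquad f_+=\gamma_+-\gamma
\]
are therefore locally convex wherever they are positive. So, if finite, they are convex on $[0,1]$.

Suppose that both are positive at $s_0$. Since $A_n$ and $B_n$ have no outliers, one of them vanishes at $0$ and one vanishes at $1$. By convexity it cannot be the same one. In particular $0<\alpha<1$. By symmetry we may assume that $f_-(0)=0=f_+(1)$. Convexity then gives $f_+>0$ on $[0,s_0]$ and $f_->0$ on $[s_0,1]$, so the level $\alpha$ is open. But $\gamma(0)=\gamma_-(0)$ and $\gamma(1)=\gamma_+(1)$ mean that $N_\alpha(B_n)<i\le N_\alpha(A_n)$ for large $n$. This contradicts condition 3.
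\end{proof}

The same monotonicity justifies Remark \ref{re:open}. Take $A_n$ and $B_n$ without outliers and with equal counts at the common level $\alpha$. Compare each of the two groups of paths with bridges that have a common starting point and a common end point. For general $\tau$, this shows that the gap at time $s$ has length at least
\[
(1-s)g_0+sg_1-2\left(\sqrt\alpha+\sqrt{1-\alpha}\right)\sqrt{s(1-s)/\tau},
\]
which is positive for all $s$ when $\tau g_0g_1>2$.

\begin{proof}[Proof of the implications $1\Rightarrow2\Rightarrow3$ in Theorem \ref{thm:main2}]
The first implication is immediate. Assume 2. Then $A_n$ and $B_n$ have no outliers, and by Male's theorem \cite{Ma} neither has $X_s$, for each fixed $s$. At an open level the gap of $\rho_s$ moves continuously and its length is bounded below. Take a fine grid of times in $[0,1]$. By (\ref{eq:holder}) and Weyl's inequality, with probability tending to one the number of eigenvalues to the left of the gap is the same at consecutive times of the grid. Hence $N_\alpha(A_n)=N_\alpha(B_n)$ for large $n$.
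\end{proof}

\section{The eigenvectors of the bridge}\label{se:vectors}
In this section and the next we assume condition 3 of Theorem \ref{thm:main2}, and $s\in[\kappa,1-\kappa]$. Let $u_1,\dots,u_n$ be unit eigenvectors of $X_s$. We write $\mathcal D_sY$ for the diagonal part of a matrix $Y$ in this basis, and $P_I$ for the projection onto the span of the $u_i$ with $i\in I$.

For a bounded matrix $Y$, we write $Y\approx_s0$ if $\langle\phi,Y\phi'\rangle\approx0$ for all $\F_s$-measurable unit vectors $\phi,\phi'$. The exponential bounds are then uniform in $\phi,\phi'$, as one sees by choosing a nearly worst pair for each $n$. The relation is preserved by taking adjoints and by multiplying with bounded $\F_s$-measurable matrices.

\begin{lemma}\label{le:union}
Suppose that $Y\approx_s0$. Then $\|\mathcal D_sY\|\approx0$. Moreover, for every $\eps>0$ there is $\delta>0$ such that the events
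\[
\max_{|I|\le\delta n}\|P_IY\phi\|>\eps,\qquad\|QYQ\|>\eps
\]
are rare for each $\F_s$-measurable unit vector $\phi$ and each $\F_s$-measurable projection $Q$ of rank at most $\delta n$.
\end{lemma}
\begin{proof}
Take a union bound over the $u_i$, or over $\frac14$-nets in the unit spheres of the subspaces involved. There are at most $e^{C\delta\log(1/\delta)n}$ terms.
\end{proof}

\subsection{Concentration on a single eigenvector}
\begin{lemma}\label{le:eth}
Let $k\ge1$. There are uniformly bounded $X_s$-measurable numbers $m_1,\dots,m_n$ with the following property. For every $\eps>0$ there is $c>0$, independent of $s$, such that outside a rare event
\[
\Prob\left(|\langle u_i,B^ku_i\rangle-m_i|>\eps\mid\F_s\right)\le e^{-cn},\qquad i=1,\dots,n.
\]
\end{lemma}
\begin{proof}
Label the eigenvalues at random. By a union bound it suffices to treat $i=1$.

\emph{The case $k=1$.} By (\ref{eq:density}), the conditional density of $\lambda_1$ given the other eigenvalues is $e^{n\Psi_n(x)}$, where
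\[
\Psi_n(x)=\Phi_A(x)+\Phi_B(x)-\frac{x^2}{2s(1-s)}+2\ell^{(n)}(x),\qquad
\ell^{(n)}(x)=\frac1n\sum_{j\ge2}\log|x-\lambda_j|.
\]
Up to additive constants, $\Phi_A$ and $\Phi_B$ are $n^{-1}\log I_n$ for the two integrals in (\ref{eq:density}). They are convex and uniformly Lipschitz. Let $\Psi$ be obtained from $\Psi_n$ by replacing $\ell^{(n)}$ with $\ell_s$.

When the empirical measure tends to $\rho_s$ and stays in $[-r,r]$, we have $\ell^{(n)}\to\ell_s$ in $L^1_{\rm loc}$. Since $\ell_s$ is continuous, we also have $\ell^{(n)}\le\ell_s+o(1)$ locally uniformly, as one sees by truncating the logarithm. For fixed $\delta>0$ we deduce that, outside a rare event,
\begin{equation}\label{eq:nobetter}
\Psi(x)\le C\delta\quad\text{for }|x|\le r+1,\qquad\Psi(\lambda_1)\ge-C\delta.
\end{equation}
The first bound follows from $\int e^{n\Psi_n}=1$, by Jensen's inequality on intervals of length $\delta$, because $\Psi$ is Lipschitz. The second holds because the event $\{\Psi_n(\lambda_1)<-\delta,\ |\lambda_1|\le r\}$ has probability at most $2re^{-\delta n}$.

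Fix $\theta\in(0,1)$ and take $\delta=\theta^{4/3}$. By (\ref{eq:nobetter}), (\ref{eq:biane}) and the convexity of $\Phi_A$,
\[
\Phi_B(\lambda_1+\theta)+\Phi_B(\lambda_1-\theta)-2\Phi_B(\lambda_1)\le C\theta^{4/3}.
\]
For the rest of the proof, expectations are conditional on $\F_s$. Put $B_{11}=\langle u_1,Bu_1\rangle$ and $\Lambda(t)=\log\E e^{-t(B_{11}-\E B_{11})}\ge0$. By (\ref{eq:cond}), the last inequality says that
\begin{equation}\label{eq:laplace}
\Lambda\left(\frac{n\theta}{1-s}\right)+\Lambda\left(-\frac{n\theta}{1-s}\right)\le Cn\theta^{4/3}.
\end{equation}
For small $\theta$, Markov's inequality gives the claim for $k=1$.

\emph{The general case.} Let $B'$ be the compression of $B$ to $u_1^\perp$, with eigenvalues $y_1\le\dots\le y_{n-1}$. Put $S_f=\sum f(y_l)$ and $S=\sum y_l=\Tr B-B_{11}$. We claim that
\begin{equation}\label{eq:fkg}
\log\E e^{t(S_f-\E S_f)}\le\Lambda(t)\qquad\text{for all real }t,\text{ if }0\le f'\le1.
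\end{equation}
By continuity we may assume that $B$ has distinct eigenvalues $b_1<\dots<b_n$. Under the Haar measure, $B'$ is unitarily invariant and $y$ has density proportional to $\Delta(y)$ on the box $\prod[b_l,b_{l+1}]$ \cite{Ba}. Under (\ref{eq:cond}) its density on this box is therefore proportional to
\[
\Delta(y)\,I_{n-1}\left(c'y,\operatorname{diag}(\lambda_2,\dots,\lambda_n)\right)e^{-n\lambda_1S/(1-s)},\qquad c'>0.
\]
This is log-supermodular by Lemma \ref{le:tp}, and it remains so after tilting by $e^{tS_f}$ or $e^{tS}$. Denote the tilted expectations by $\E_{tf}$ and $\E_t$. The functions $S_f$ and $S-S_f$ are increasing. For $t\ge0$ the FKG inequality gives $\E_{tf}S_f\le\E_tS_f$ and $\E(S-S_f)\le\E_t(S-S_f)$. Hence
\[
\E_{tf}S_f-\E S_f\le\E_tS-\E S.
\]
For $t\le0$ the inequalities are reversed. Integrating from $0$ to $t$ proves (\ref{eq:fkg}).

On $[-r,r]$ each power $y^l$ is a linear combination of two such functions $f$. By (\ref{eq:laplace}) and (\ref{eq:fkg}), the variables $p_l=\Tr B^l-\Tr(B')^l$ concentrate exponentially around their conditional means. They are uniformly bounded, by interlacing. Finally,
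\[
\langle u_1,(z-B)^{-1}u_1\rangle=\frac{\det(z-B')}{\det(z-B)}=\frac1z\exp\sum_{l\ge1}\frac{p_l}{lz^l},
\]
so $\langle u_1,B^ku_1\rangle$ is a fixed polynomial in $p_1,\dots,p_k$. Let $m_1$ be its value at the conditional means. All constants are uniform for $s\in[\kappa,1-\kappa]$.
\end{proof}

\subsection{Concentration on arbitrary vectors}
\begin{proposition}\label{pro:iso}
For each $k$ there is a bounded continuous function $m(s,x)$ on $[\kappa,1-\kappa]\times\mathbb R$ such that $B^k-m(s,X_s)\approx_s0$ for every $s$.
\end{proposition}
\begin{proof}
Take $\eps$ and $c$ as in Lemma \ref{le:eth}. Let $\phi$ be an $\F_s$-measurable unit vector in the spectral subspace of $X_s$ for an interval of length $\eta$ containing $\lambda_i$. Choose a unitary $O$ with $Ou_i=\phi$ that is the identity on the orthogonal complement of $u_i$ and $\phi$. Then $O^*X_sO-X_s$ has trace norm at most $8\eta$. By (\ref{eq:cond}), the conditional law of $O^*BO$ has density at most $e^{Cn\eta}$ with respect to that of $B$. With $\eta=c/(2C)$ we obtain, outside a rare event,
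\begin{equation}\label{eq:window}
\Prob\left(|\langle\phi,B^k\phi\rangle-m_i|>\eps\mid\F_s\right)\le e^{-cn/2}.
\end{equation}
In particular, $|m_i-m_j|\le2\eps$ whenever $|\lambda_i-\lambda_j|\le\eta$.

By the Arzel\`a--Ascoli argument, every typical sequence therefore has a subsequence along which $\max_i|m_i-m(\lambda_i)|\to0$ for some continuous function $m$. Its restriction to $S_{\rho_s}$ does not depend on the sequence, because $\int x^lm\,\D\rho_s=\varphi(x_s^lb^k)$ for all $l$. Call this restriction $m(s,\cdot)$. Since $\eta$ does not depend on $s$, these functions have a common modulus of continuity. We extend them to a bounded equicontinuous family on $\mathbb R$. By Proposition \ref{pro:noout},
\begin{equation}\label{eq:mi}
\max_i|m_i-m(s,\lambda_i)|\approx0,
\end{equation}
and this remains true for any other bounded continuous extension.

Now let $\phi$ be any $\F_s$-measurable unit vector. Choose finitely many real continuous functions $\chi_l$, supported in intervals of length $\eta$, with $\sum\chi_l^2=1$ on $[-r,r]$. By (\ref{eq:comm}) and polynomial approximation, $[\chi_l(X_s),B^k]\approx_s0$. With $\phi_l=\chi_l(X_s)\phi$ and $Y=B^k-m(s,X_s)$, it follows that
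\[
\langle\phi,Y\phi\rangle\approx\sum_l\langle\phi_l,Y\phi_l\rangle.
\]
By (\ref{eq:window}) and (\ref{eq:mi}), the right side has modulus at most $4\eps\sum\|\phi_l\|^2=4\eps$ outside a rare event. Polarization gives $Y\approx_s0$.

It remains to check continuity in $s$. Let $s<t$ and let $f$ be bounded and continuous. The result at time $t$ gives
\[
\int f\,m(s,\cdot)\,\D\rho_s=\varphi(f(x_s)b^k)=\varphi(f(x_s)m(t,x_t)).
\]
Therefore
\[
\sup_{x\in S_{\rho_s}}|m(s,x)-m(t,x)|\le\|m(t,x_t)-m(t,x_s)\|.
\]
The right side tends to zero uniformly as $t-s\to0$, because a bounded equicontinuous family on $[-r,r]$ is approximated to any accuracy by finitely many polynomials. So $m$ is continuous on the compact set $\{(s,x):x\in S_{\rho_s}\}$. We replace it by a bounded continuous extension from this set.
\end{proof}

\begin{corollary}\label{cor:words}
For each word $F$ in two letters there are bounded continuous functions $f^\pm_F$ on $[\kappa,1-\kappa]\times\mathbb R$ such that the matrices
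\begin{equation}\label{eq:centered}
F^+=F(X_s,X_{1-\kappa})-f^+_F(s,X_s),\qquad F^-=F(X_s,X_\kappa)-f^-_F(s,X_s)
\end{equation}
satisfy $F^+\approx_s0$ and $\|\mathcal D_sF^\pm\|\approx0$.
\end{corollary}
\begin{proof}
Substitute (\ref{eq:future}) for $X_{1-\kappa}$. By Lemma \ref{le:loop} and induction on the degree, every word in $X_s,B,G$ agrees, in the sense of $\approx_s$, with a linear combination of the matrices $X_s^iB^j$. The coefficients are polynomials in $s$ and in limiting traces, so they are continuous in $s$. Proposition \ref{pro:iso} and Lemma \ref{le:union} give the statements for $F^+$. The statement for $F^-$ follows by reversing time.
\end{proof}

\subsection{Freeness over the diagonal}
We now show that the past and the future of the bridge are free over the diagonal, in the strong sense of $\approx_s$.

\begin{proposition}\label{pro:free}
Let $Y_1,\dots,Y_k$ be matrices of the form $F^+$ in (\ref{eq:centered}), and let $C_1,\dots,C_{k-1}$ be matrices of the form $F^-$. Then
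\begin{equation}\label{eq:reduced}
\Omega=Y_1C_1Y_2\cdots C_{k-1}Y_k\approx_s0.
\end{equation}
\end{proposition}
\begin{proof}
We use induction on $k$, the case $k=1$ being Corollary \ref{cor:words}. Work in the basis $u_j$. Conjugating $X_{1-\kappa}$ by $\operatorname{diag}(e^{i\theta_j})$, with independent uniform angles, does not change its law given $\F_s$. The fields $\partial_j=-i\partial/\partial\theta_j$ have zero divergence, and
\[
\partial_jY_l=[E_{jj},Y_l],\qquad\partial_jC_l=0.
\]
Write $\Omega=Y_1\Omega_1$. For $\F_s$-measurable unit vectors $\phi,\phi'$, put $v=Y_1^*\phi$ and $w=\Omega_1\phi'$. Then $Z=\langle\phi,\Omega\phi'\rangle=\sum\bar v_jw_j$, and
\[
\partial_j(\bar v_jw_j)=-\bar v_jw_j+e_j,\qquad
e_j=\bar\phi_j(Y_1)_{jj}w_j+\sum_{\Omega_1=\Omega'\Omega''}\pm\,\bar v_j\,\Omega'_{jj}\,(\Omega''\phi')_j.
\]
The sum is over the nonempty initial segments $\Omega'$ of $\Omega_1$. Each of them is either $C_1$, or a shorter product of the form (\ref{eq:reduced}) multiplied by bounded $\F_s$-measurable matrices. So all the diagonals that occur are negligible, and $\sum_j|e_j|\approx0$ by the Cauchy--Schwarz inequality.

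Let $\chi:\mathbb C\to\mathbb C$ be smooth and compactly supported, with $\chi(z)=z$ for $|z|\le1$. For a constant $L$ define
\[
\xi=-\sum_jL\chi(n\bar v_jw_j/L)\,\partial_j,\qquad I=\{j:n|v_jw_j|>L\}.
\]
Then $n^{-1}\operatorname{div}\xi=Z+R$, where
\[
|R|\le C\sum_j|e_j|+C\|P_Iv\|\|w\|,\qquad|I|\le n\|v\|\|w\|/L,
\]
and $C$ does not depend on $L$. Given $\eps>0$, Lemma \ref{le:union} for $Y_1^*$ shows that $\{|R|>\eps\}$ is rare once $L$ is large. The field $\xi$ acts on each $Y_l$ as the commutator with a diagonal matrix of norm at most $CL$. Hence $\xi Z$ and $\xi\bar Z$ are bounded. Lemma \ref{le:ibp} gives $\lim_{\delta\downarrow0}\limsup_n\|Z\|_{\delta n}\le\eps$, and $\eps$ is arbitrary.
\end{proof}

\section{The boundedness of the conditioned resolvent}\label{se:invert}
We now fix a typical sequence, so that the rest of the argument is deterministic. All times in this section are rational.

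Consider the $C^*$-algebra of bounded matrix sequences modulo those that tend to zero in norm. Its norm is $\limsup_n\|\cdot\|$. Let $\hat x_s$ be the class of $X_s$. Let $\mathcal B$ be the unital $C^*$-algebra generated by all $\hat x_s$, and $\mathcal B_s$ the one generated by the $\hat x_t$ with $t\le s$. The normalized traces converge, so there is a $*$-homomorphism
\[
\pi:\mathcal B\to\mathcal A,\qquad\pi(\hat x_s)=x_s.
\]
Let $\mathcal J_s=\mathcal B_s\cap\ker\pi$. By Proposition \ref{pro:noout}, $\pi$ is injective on each $C^*(\hat x_s)$. Our aim is to show that it is injective on $C^*(\hat x_\kappa,\hat x_{1-\kappa})$.

Let $E_s$ be the trace-preserving conditional expectation from the von Neumann algebra of $(\mathcal A,\varphi)$ onto the one generated by $\pi(\mathcal B_s)$. Define the closed $\mathcal B_s$-bimodule
\[
\mathcal N_s=\{w\in\mathcal B:\ E_s\pi(w)=0,\ \text{and }jwj'=0\text{ for all }j,j'\in\mathcal J_s\}.
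\]

\begin{lemma}\label{le:null}
The class $\hat\Omega$ of each product (\ref{eq:reduced}) belongs to $\mathcal N_s$.
\end{lemma}
\begin{proof}
Let $j,j'$ be polynomials in the $X_t$, $t\le s$, with coefficients in $\mathbb Q+i\mathbb Q$. By Proposition \ref{pro:free} and Lemma \ref{le:union}, $\tr(j\Omega)\to0$. Hence $E_s\pi(\hat\Omega)=0$.

Given $\eps$, take $\delta$ from Lemma \ref{le:union} for $\Omega$. Let $Q$ be the projection onto the top $\lfloor\delta n\rfloor$ eigenvectors of $j^*j+j'j'^*$. Then $\|Q\Omega Q\|\le\eps$ for large $n$, while
\[
\|j(1-Q)\|^2,\ \|(1-Q)j'\|^2\le\delta^{-1}\tr(j^*j+j'j'^*).
\]
In $\mathcal B$ this gives
\[
\|j\hat\Omega j'\|\le\eps\|j\|\|j'\|+\|\hat\Omega\|(\|j\|+\|j'\|)\left(\delta^{-1}\varphi(\pi(j^*j+j'j'^*))\right)^{1/2}.
\]
As $\delta$ does not depend on $j,j'$, this inequality extends to all $j,j'\in\mathcal B_s$. For $j,j'\in\mathcal J_s$ the last term vanishes, and we let $\eps\to0$.
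\end{proof}

Let $\mathcal C$ be the $C^*$-algebra of families $(f(s,\hat x_s))_s$, indexed by rational $s\in[\kappa,1-\kappa]$, where $f$ is continuous on $[\kappa,1-\kappa]\times\mathbb R$. These families are uniformly continuous in $s$ for the norm, and $\pi$ acts isometrically on $\mathcal C$. The maps $\mathcal D_s$ pass to classes of sequences. By Corollary \ref{cor:words} and density, $\mathcal D=(\mathcal D_s)_s$ is a conditional expectation from each of $C^*(\mathcal C,\hat x_\kappa)$ and $C^*(\mathcal C,\hat x_{1-\kappa})$ onto $\mathcal C$. We apply all maps entrywise to matrices.

Fix $k\ge1$ and self-adjoint matrices
\[
p\in M_k(C^*(\hat x_\kappa)),\qquad q\in M_k(C^*(\hat x_{1-\kappa})),
\]
and let $z_\infty$ be the largest point of the spectrum of $\pi(p+q)$. The next lemma is a form of the subordination property of Biane \cite{Bi2} and Voiculescu \cite{V}. The resolvent identity in its proof goes back to Haagerup; see \cite{L}.

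\begin{lemma}\label{le:sub}
There is an analytic function $\Sigma$ from $\{\operatorname{Re}z>z_\infty\}$ to $M_k(\mathcal C)$ such that $L_s(z)=z-p-\Sigma_s(z)$ has the following properties.
\begin{enumerate}
\item $\pi(L_s(z))^{-1}=E_s\left[(z-\pi(p+q))^{-1}\right]$. In particular, for real $z$ the element $L_s(z)$ is self-adjoint and $\pi(L_s(z))\ge z-z_\infty$.
\item For large $z$ and all $s$, we have $(z-p-q)^{-1}-L_s(z)^{-1}\in M_k(\mathcal N_s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h_p(\omega)=\omega-\left(\mathcal D[(\omega-p)^{-1}]\right)^{-1}$, and define $h_q$ likewise. For $\Sigma$ in a fixed ball of $M_k(\mathcal C)$ and large $z$, we have $h_p(z-\Sigma)=\mathcal Dp+O(1/z)$, analytically in $\Sigma$. By the contraction principle, the equations
\[
\Sigma=h_q(z-\Sigma'),\qquad\Sigma'=h_p(z-\Sigma)
\]
have a bounded solution in $M_k(\mathcal C)$ that is analytic for large $z$. Put
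\[
R_1=(z-\Sigma-p)^{-1},\qquad R_2=(z-\Sigma'-q)^{-1},\qquad g=(z-\Sigma-\Sigma')^{-1}.
\]
The equations say that $R_i^\circ=R_i-g$ satisfies $\mathcal DR_i^\circ=0$. We have
\[
z-p-q=R_1^{-1}+R_2^{-1}-g^{-1}=R_1^{-1}\left(g-R_1^\circ g^{-1}R_2^\circ\right)R_2^{-1}.
\]
Since $R_i^\circ=O(z^{-2})$, this gives the convergent expansion
\[
(z-p-q)^{-1}=(g+R_2^\circ)\sum_{l\ge0}\left(g^{-1}R_1^\circ g^{-1}R_2^\circ\right)^lg^{-1}R_1.
\]
One term is $R_1$. Up to outer factors in $M_k(\mathcal B_s)$, every other term is an alternating product of $R_2^\circ$ and $g^{-1}R_1^\circ g^{-1}$ that begins and ends with $R_2^\circ$. The entries of these two factors have zero diagonal. They are therefore norm limits of linear combinations of the classes of the $F^+$ and of the $F^-$, respectively. Lemma \ref{le:null} now gives property 2. Applying $E_s\pi$ gives the identity in property 1 for large $z$.

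For $\operatorname{Re}z>z_\infty$, the real part of $(z-\pi(p+q))^{-1}$ is strictly positive. Its image under $E_s$ is therefore invertible, with bounds that are locally uniform in $z$ and uniform in $s$. So the identity in property 1 continues the family $(\pi(\Sigma_s(z)))_s$ analytically to this half plane. By the identity theorem it stays in the closed subspace $\pi(M_k(\mathcal C))$, and we lift it to $M_k(\mathcal C)$. The inequality follows from $(z-\pi(p+q))^{-1}\le(z-z_\infty)^{-1}$.
\end{proof}

We call $L_s(z)^{-1}$ the conditioned resolvent. We can now show that it exists in $M_k(\mathcal B)$, and not only after applying $\pi$.

\begin{theorem}\label{thm:inv}
For every $s\in[\kappa,1-\kappa]$ and every real $z>z_\infty$, the element $L_s(z)$ is invertible. In particular, the largest point of the spectrum of $p+q$ is $z_\infty$.
\end{theorem}
\begin{proof}
Fix $d>0$. All $L_s(z)$ are positive and invertible when $z$ exceeds some $z_1$. Since $\Sigma$ takes values in $M_k(\mathcal C)$, there is a finite partition of $[\kappa,1-\kappa]$ whose consecutive points $s<t$ satisfy
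\begin{equation}\label{eq:step}
\|L_s(z)-L_t(z)\|\le d/4,\qquad z_\infty+d\le z\le z_1.
\end{equation}
The partition may include any given time. We prove invertibility for all $z\ge z_\infty+d$ by induction along it. At the first point, $L_\kappa(z)$ lies in $M_k(C^*(\hat x_\kappa))$, where $\pi$ is injective, so it is invertible.

Suppose that the claim holds at $s$ and fails at the next point $t$. Let $z_*\ge z_\infty+d$ be the largest $z$ for which $L_t(z)$ is not invertible. Then $L_t(z)$ is positive and invertible for $z>z_*$. Put
\[
j=\left((d-L_s(z_*))_+\right)^{1/2}.
\]
Since $\pi(L_s(z_*))\ge d$, we have $j\in M_k(\mathcal J_s)\subset M_k(\mathcal J_t)$. Also $L_s(z_*)+j^2\ge d$, so by (\ref{eq:step})
\begin{equation}\label{eq:lower}
L_t(z)+j^2\ge d/2\qquad\text{for $z$ near }z_*.
\end{equation}
Property 2 of Lemma \ref{le:sub}, at the times $t$ and $s$, gives for large $z$
\[
jL_t(z)^{-1}j=j(z-p-q)^{-1}j=jL_s(z)^{-1}j.
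\]
By analyticity the two outer expressions agree for all $z>z_*$. By the induction hypothesis the one on the right is bounded there, say by $M$. Thus $\|L_t(z)^{-1/2}j\|^2\le M$, that is, $j^2\le ML_t(z)$. With (\ref{eq:lower}) we get $(1+M)L_t(z)\ge d/2$. Letting $z\downarrow z_*$ shows that $L_t(z_*)$ is invertible, which is a contradiction.

Finally, $E_{1-\kappa}$ fixes the resolvent of $\pi(p+q)$, and $\pi$ is injective on $C^*(\hat x_{1-\kappa})$. So $\Sigma_{1-\kappa}(z)=q$ and $L_{1-\kappa}(z)=z-p-q$.
\end{proof}

\begin{proof}[Proof of the implication $3\Rightarrow1$ and of (\ref{eq:exp})]
We use Pisier's linearization argument \cite{P}. Every self-adjoint matrix over the operator system $C^*(\hat x_\kappa)+C^*(\hat x_{1-\kappa})$ has the form $p+q$. By Theorem \ref{thm:inv}, $\pi$ is injective on this operator system and its inverse is unital and completely positive.

Represent $\mathcal B$ faithfully on a Hilbert space. By Arveson's theorem the inverse extends to a unital completely positive map on $C^*(x_\kappa,x_{1-\kappa})$. This map is a $*$-homomorphism on $C^*(x_\kappa)$ and on $C^*(x_{1-\kappa})$, so both lie in its multiplicative domain. It is therefore a $*$-homomorphism, and
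\[
\limsup_n\|F(X_\kappa,X_{1-\kappa})\|\le\|F(x_\kappa,x_{1-\kappa})\|
\]
for every polynomial $F$. Letting $\kappa\to0$ and using (\ref{eq:holder}), we obtain $\limsup\|F(A,B)\|\le\|F(a,b)\|$. The bound $\liminf\|F(A,B)\|\ge\|F(a,b)\|$ follows from the convergence of traces and the faithfulness of $\varphi$. Both bounds hold along every typical sequence, which proves (\ref{eq:exp}) and completes the proof of Theorem \ref{thm:main2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
We first bound the norms. Suppose that the largest modulus among all $2n$ eigenvalues is attained at an eigenvalue $x$ of $M_1$, and that $|x|$ is large. Compare the joint density of the eigenvalues with its integral over $x\in[0,1]$, the other eigenvalues being fixed. The factor $I_n$ changes by at most $e^{n\tau|x|(|x|+1)}$. By Jensen's inequality, the Vandermonde factor contributes at most $(C|x|)^{2n}$ to the ratio. Since $\deg V\ge4$, the ratio is at most $e^{-cnx^4}$. The same argument applies to $M_2$. Hence $\|M_1\|$ and $\|M_2\|$ are bounded by a constant outside a rare event.

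By Theorem \ref{thm:known}, every subsequence therefore has a further subsequence along which the two spectra almost surely satisfy the hypotheses of Theorems \ref{thm:main1} and \ref{thm:main2}, with deterministic $\mu$ and $\nu$. Given the spectra, $(M_1,M_2)$ is an HCIZ ensemble. Theorem \ref{thm:main1} thus gives convergence in distribution.

There are at most countably many open levels. If the conditions on the eigenvalues hold, we can thin the subsequence so that condition 3 of Theorem \ref{thm:main2} holds almost surely, and strong convergence follows. Conversely, suppose that $(M_1,M_2)$ converges strongly. We can thin the subsequence so that, for almost every sequence of spectra, the conditional laws converge strongly. Then condition 3 holds almost surely along it, which gives the stated conditions on the eigenvalues.
\end{proof}

\end{document}
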